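\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-nn}{Theorem}
\newtheorem*{theorem-main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dimp}{\dim_{\mathrm{P}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{Rational cross sections and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

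\begin{abstract}
A Lie group of positive dimension is shown to be amenable if and only if each of its free probability measure preserving actions has a cross section with countably many return times. When the group is not amenable, the return times to any cross section of a weak Poisson factor have full packing dimension, and adjoining a Poisson process to an ergodic action never helps to make them countable. As an application, no random tiling of the hyperbolic plane by copies of finitely many compact polygons is a weak Poisson factor.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the geometry of cross sections for actions of Lie groups. A reader who prefers a concrete picture may keep in mind the group \(\mathrm{PSL}_2(\mathbb{R})\) moving a random configuration of points around the hyperbolic plane. A cross section for an action \(G\acts X\) is a Borel set \(C\subseteq X\) that meets every orbit in a non-empty uniformly discrete set. The relative positions of its points make up the set of \emph{return times}
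\[ \Ret(C)=\{g\in G: gC\cap C\neq\varnothing\}. \]
Every free action has a cross section \cite{Forrest,Kechris}, in fact a great many, and we ask how small the set of return times can be made. Let us call \(C\) \emph{rational} if \(\Ret(C)\) is countable, and \emph{\(\Lambda\)-rational} if \(\Ret(C)\) lies in a given countable subgroup \(\Lambda\). Actions that come from lattices, from cut-and-project sets \cite{BHK}, or from tilings of finite local complexity have rational cross sections. Having one is therefore the least that is needed to code an action by rigid geometric pieces.

\subsection{Known results}

For flows the decisive result is due to D.~Rudolph \cite{Rudolph76}, who later obtained a version for \(\mathbb{R}^n\) \cite{Rudolph88}. We abbreviate ``probability measure preserving'' to p.m.p., and ignore invariant null sets when speaking of such actions.

\begin{theorem-nn}[Rudolph]
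Given rationally independent \(\alpha,\beta>0\), every free p.m.p.\ action of \(\mathbb{R}\) has a cross section all of whose gaps equal \(\alpha\) or \(\beta\).
\end{theorem-nn}

K.~Slutsky \cite{Slutsky-regular} proved this on every orbit of a free Borel flow, and in \cite{Slutsky-time} he constructed rational cross sections in all dimensions.

\begin{theorem-nn}[Slutsky]
Every free Borel action of \(\mathbb{R}^n\) has a \(\mathbb{Q}^n\)-rational cross section.
\end{theorem-nn}

Such cross sections have become a working tool, because they reduce a construction on orbits to countably many cases \cite{DS,SSW}. B.~Duckworth and Slutsky \cite[Lemma 2.1]{DS} showed, for non-discrete non-compact locally compact groups and dense \(\Lambda\), that a \(\Lambda\)-rational cross section of a free action can be enlarged to one that encodes the whole action. Existence of the initial cross section is a hypothesis of their lemma. For p.m.p.\ actions of amenable groups it follows from hyperfiniteness \cite{CFW} and the reduction of cocycles to dense subgroups \cite{GS}. To our knowledge it has not been determined for which Lie groups the hypothesis is always satisfied.

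The closest result in the negative direction concerns lattices. A \emph{weak Poisson factor} is a weak limit of factors of the Poisson process; the notion of a weak factor is due to M.~Ab\'ert and S.~Mellick \cite{AM}. In their work on hard spheres, L.~Bowen, M.~Michelen, and W.~Perkins \cite{BMP} proved that lattice actions are not weak Poisson factors, in a setting that covers the isometry group of the hyperbolic plane.

\subsection{Main Theorem}

We settle the existence question for p.m.p.\ actions of all Lie groups. The groups are second countable, but need not be connected or unimodular.

\begin{theorem-main}[see Theorem \ref{thm:main}]
Let \(G\) be a Lie group of dimension \(d\ge1\), and let \(\Lambda\le G\) be a countable dense subgroup. The following are equivalent.
\begin{enumerate}[(i)]
\item \(G\) is amenable.
\item Every free p.m.p.\ action of \(G\) has a \(\Lambda\)-rational cross section.
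\item The Poisson action of \(G\) has a rational cross section.
\item Some weak Poisson factor has a cross section whose set of return times has packing dimension less than \(d\).
\end{enumerate}
\end{theorem-main}

The new implication is (iv)\(\Rightarrow\)(i). It shows that Rudolph's theorem fails badly outside of the amenable world: the return times cannot even be confined to countably many hypersurfaces. Packing dimension cannot be traded for Hausdorff dimension here, since the latter can always be made zero (Proposition \ref{prop:hausdorff}).

There are two refinements. One may try to make only some of the return times rational, namely those within the classes of a subequivalence relation. For weak Poisson factors of a group with finitely many components, this is possible exactly when the subrelation is hyperfinite (Theorem \ref{thm:sub}). One may also use the Poisson process as extra randomness on top of a given action. This gains nothing.

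\begin{theorem-nn}[see Theorem \ref{thm:descent}]
Let \(G\) be a non-amenable Lie group of positive dimension. If the product of an ergodic action with the Poisson action has a \(\Lambda\)-rational cross section, then so does the action itself.
\end{theorem-nn}

The first refinement has a geometric consequence, in which neither finite local complexity nor any edge-to-edge condition is assumed.

\begin{theorem-nn}[see Theorem \ref{thm:tilings}]
No invariant random tiling of the hyperbolic plane by isometric copies of finitely many compact polygons is a weak Poisson factor.
\end{theorem-nn}

\subsection{Lattices versus rational cross sections}

The argument of \cite{BMP} restricts a lattice action to a discrete free subgroup, and shows that a smooth action of a free group is not a weak Bernoulli factor. A rational cross section does not come with a smooth action. Its return times may be dense in \(G\), they may vary from point to point in an arbitrary measurable way, and their distribution may have infinite entropy. For a subrelation there need not even be an acting group in sight.

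We start instead from an idea of E.~Cs\'oka, V.~Harangi, and B.~Vir\'ag \cite{CHV}. They prove entropy inequalities for factors of i.i.d.\ on graphs by revealing the labels in a random order and recording how much information each label contributes. We use the Poisson counterpart of this record. Applied to finer and finer approximations of the position of a point of the cross section, it produces an equivariant family of measures on any compact \(G\)-space.

\medskip

Section \ref{sec:basic} fixes the terminology, and Section \ref{sec:overview} describes the argument informally. The technical work is in Sections \ref{sec:entropy} and \ref{sec:measures}. Section \ref{sec:moving} contains the constructions of cross sections. The Main Theorem and its refinements are proved in Section \ref{sec:main}, and Section \ref{sec:tilings} is devoted to point sets and tilings.

\section{Basic concepts}
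\label{sec:basic}

\emph{Throughout the paper \(G\) is a second countable Lie group of dimension \(d\ge1\).} We fix a left Haar measure \(m\), and let \(\dist\) be the minimum of \(1\) and a left invariant Riemannian distance. This metric is complete, and the group operations are Lipschitz on compact sets. The norm \(\|\cdot\|\) of a signed measure is its total variation, so that mutually singular probability measures are at distance \(2\).

Recall that a second countable locally compact group is amenable if and only if each of its continuous actions on a non-empty compact metrizable space has an invariant probability measure \cite[Section 4.1]{Zimmer}. An amenable group carries a \emph{Reiter sequence}: probability measures \(a_k\) such that \(\|ga_k-a_k\|\to0\) for all \(g\).

All actions are Borel actions on standard Borel spaces. The measure of a p.m.p.\ action \(G\acts X\) is denoted by \(\mu_X\). For such actions we pass to invariant conull Borel subsets without further mention.

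\subsection{Cross sections}

A \emph{cross section} is a Borel set \(C\subseteq X\) such that \(GC=X\) and \(e\) is an isolated point of \(\Ret(C)\). The second condition means that \((u,z)\mapsto uz\) is injective on \(U\times C\) for some neighborhood \(U\) of \(e\). The map \(G\times C\to X\) is then countable-to-one. By the Luzin--Novikov theorem it sends Borel sets to Borel sets and has a Borel right inverse.

Let \(E_C\) be the restriction of the orbit equivalence relation to \(C\). When the action is free, the cocycle \(\rho:E_C\to G\) is defined by \(\rho(z,z')z=z'\), and \(\Ret(C)=\rho(E_C)\). A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of a sequence of Borel equivalence relations with finite classes.

A cross section of a p.m.p.\ action carries a finite measure \(\nu\) such that
\begin{equation}\label{eq:transverse}
\mu_X(QA)=m(Q)\nu(A)\qquad\text{for Borel } Q\subseteq U,\ A\subseteq C.
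\end{equation}
Indeed, integrating the counting measures on the fibers of \(G\times C\to X\) against \(\mu_X\) gives a left invariant measure on \(G\times C\), which must have the form \(m\otimes\nu\). We have \(\nu(A)=0\) if and only if \(\mu_X(GA)=0\), so \(\nu\) is \(E_C\)-quasi-invariant. It is \(E_C\)-invariant when \(G\) is unimodular and the action is free \cite[Proposition 4.3]{KPV}.

A \emph{shift} of \(C\) is a Borel map \(h:C\to G\) such that \(z\mapsto h(z)z\) is injective and its image is a cross section. If \(O\) is a neighborhood of \(e\) with \(OO\subseteq U\), then every Borel map \(C\to O\) is a shift. For a free action, the relative positions of the shifted points are
\[ \rho^h(z,z')=h(z')\rho(z,z')h(z)^{-1}. \]

\subsection{Packing dimension}

Let us say that a compact set is \emph{\(s\)-thin} if, for some constant \(K\) and all \(0<\delta\le1\), it can be covered by at most \(K\delta^{-s}\) sets of diameter at most \(\delta\). The \emph{packing dimension} \(\dimp S\) of a subset of \(G\), or of \(\mathbb{R}\), is the infimum of those \(s\) for which \(S\) can be covered by countably many \(s\)-thin sets; see \cite[Chapter 5]{Mattila}. Countable sets have dimension \(0\), and \(\dimp G=d\).

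\subsection{The Poisson action}

Let \(\Omega\) be the Polish space of locally finite counting measures on \(G\times[0,\infty)\), with \(G\) acting by left translations in the first coordinate. The \emph{Poisson action} is \(G\acts\Omega\) equipped with the law \(\mu_\Omega\) of the Poisson process of intensity \(\ell=m\otimes\mathrm{Leb}\). It is free, because the second coordinates of the points are almost surely distinct. It is mixing when \(G\) is not compact. Every invariant Poisson process on \(G\), or on \(G/K\) with \(K\) compact, is a factor of it, with or without i.i.d.\ marks. So is \(\Omega\times\Omega\), as one sees by splitting \([0,\infty)\) into two sets of infinite measure.

\begin{definition}
Let \(G\) act continuously on a Polish space \(W\), let \(\pi_k:\Omega\to W\) be equivariant Borel maps, and suppose that the measures \((\pi_k)_*\mu_\Omega\) converge weakly to a probability measure \(\mu_W\). The action \(G\acts(W,\mu_W)\), as well as any factor of it, is called a \emph{weak Poisson factor}.
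\end{definition}

If \(X\) is a weak Poisson factor, then \(X\times\Omega\) is a free weak Poisson factor, as witnessed by the maps \(\pi_k\times\mathrm{id}\).

\section{Overview of the proof}
\label{sec:overview}

This section is informal, and nothing in it is used later.

\subsection{The big picture}

A cross section of the Poisson action is a rule that places points in \(G\) according to the Poisson configuration. Consider such a point near the identity. By \eqref{eq:transverse} its position is uniformly distributed, so locating it to within \(2^{-n}\) takes about \(dn\) bits. These bits have to come from somewhere in the configuration, and there is an equivariant way to say where: a measure on \(G\) whose total mass is the entropy in question.

Suppose that the cross section is rational. The position of one point then determines the position of its neighbor, up to a number of bits that is negligible as \(n\to\infty\). The two positions thus carry nearly the same information, and this information must come from the same places. After normalization we obtain almost invariant probability measures on \(G\), which is impossible unless \(G\) is amenable.

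\subsection{Return times of small dimension}

If the return times form a set of dimension \(s<d\), then the two positions share only a fraction \(1-s/d\) of their information. The corresponding measures overlap but need not be close. What saves the argument is that the same bound holds for all pairs of points, however distant. A uniform overlap can be upgraded to exact equivariance by taking the shortest vector in a convex hull.

To let \(n\to\infty\) we push the measures from \(G\) to a compact \(G\)-space. Compactness also allows us to take weak limits of factors at no extra cost.

\section{Localization of entropy}
\label{sec:entropy}

\emph{In this section and the next we fix a non-empty compact metrizable \(G\)-space \(B\).} Put \(\varphi(t)=t\log t\). For a bounded non-negative function \(F\) on a probability space let
\[ \Ent(F)=\EE\,\varphi(F)-\varphi(\EE F). \]
The indicator of a set of measure \(p\) has entropy \(p\log(1/p)\). On functions with a given uniform bound, \(\Ent\) is uniformly continuous in the \(L^1\) norm.

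\begin{definition}
A \emph{localization of entropy} for a p.m.p.\ action \(G\acts W\) is a map \(\Phi\), from non-negative elements of \(L^\infty(W)\) to finite positive measures on \(B\), such that
\begin{enumerate}[(L1)]
\item \(\|\Phi(F)\|=\Ent(F)\);
\item \(\Phi(F+F')\le\Phi(F)+\Phi(F')\);
\item \(\Phi(gF)=g\Phi(F)\), where \((gF)(w)=F(g^{-1}w)\).
\end{enumerate}
\end{definition}

\subsection{Existence}

The first two conditions force continuity, so it is enough to define \(\Phi\) on a dense class of functions.

\begin{lemma}\label{lem:extend}
Let \(\cA\) be a \(G\)-invariant vector lattice of bounded Borel functions on \(W\) that contains the constants and is dense in \(L^1\). If \(\Phi\) is defined and satisfies (L1)--(L3) on \(\cA_+=\{F\in\cA:\inf F>0\}\), then it extends to a localization of entropy. Any localization is continuous, on uniformly bounded sets, from the \(L^1\) norm to the total variation norm.
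\end{lemma}

\begin{proof}
Suppose that \(F\) and \(F''-F\) belong to \(\cA_+\). The measure \(\Phi(F)+\Phi(F''-F)-\Phi(F'')\) is positive, so its norm can be computed from (L1). This gives
\[ \|\Phi(F'')-\Phi(F)\|\le 2\,\Ent(F''-F)+\Ent(F)-\Ent(F''). \]
Given \(F,F'\in\cA_+\), compare each of them with \(F''=\max(F,F')+\epsilon\) and let \(\epsilon\to0\). It follows that \(\Phi\) is uniformly \(L^1\)-continuous on uniformly bounded subsets of \(\cA_+\). By truncation, every non-negative element of \(L^\infty\) is an \(L^1\)-limit of a uniformly bounded sequence in \(\cA_+\). Thus \(\Phi\) extends by continuity, and (L1)--(L3) pass to the limit. The same estimate proves the last assertion.
\end{proof}

The construction below is a continuous time version of the random order in \cite{CHV}. Formula \eqref{eq:wu} is the one behind L.~Wu's modified logarithmic Sobolev inequality \cite{Wu}; we include a proof in the elementary case that we need.

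\begin{proposition}\label{prop:local}
Every weak Poisson factor has a localization of entropy.
\end{proposition}

\begin{proof}
We begin with the Poisson action. Let \(\cA\) consist of the bounded Borel functions on \(\Omega\) that depend only on the restriction of the configuration to some compact set. Let \(\eta_t\) be a Poisson process of intensity \(t\ell\), and put \(T_tf(\omega)=\EE f(\omega+\eta_t)\). On the Banach space of bounded Borel functions that depend only on a given compact set, we have \(T_t=\exp(tL)\) for the bounded operator
\[ Lf(\omega)=\int\bigl(f(\omega+\delta_v)-f(\omega)\bigr)\,d\ell(v). \]
To see this, condition on the number of points of \(\eta_t\) in that set.

Given \(F\in\cA_+\), let \(F_t=T_{1-t}F\) for \(0\le t\le1\). These functions take values in a fixed compact subinterval of \((0,\infty)\), where \(\varphi\) is smooth. Evaluating at the empty configuration \(0\), set \(r(t)=T_t(\varphi\circ F_t)(0)\). Then \(r(1)-r(0)=\Ent(F)\), and
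\[ r'(t)=T_t\bigl(L(\varphi\circ F_t)-\varphi'(F_t)\,LF_t\bigr)(0)
=\EE\int\psi\bigl(F_t(\eta_t),F_t(\eta_t+\delta_v)\bigr)\,d\ell(v), \]
where
\[ \psi(a,b)=\varphi(b)-\varphi(a)-\varphi'(a)(b-a)=b\log(b/a)-b+a\ge0. \]
Therefore
\begin{equation}\label{eq:wu}
\Ent(F)=\int i_F\,d\ell,\qquad\text{where}\quad i_F(v)=\int_0^1\EE\,\psi\bigl(F_t(\eta_t),F_t(\eta_t+\delta_v)\bigr)\,dt.
\end{equation}
The function \(\psi\) is convex and positively homogeneous, hence subadditive, while \(F\mapsto F_t\) is linear. So \(i_{F+F'}\le i_F+i_{F'}\). Invariance of \(\ell\) gives \(i_{gF}(gv)=i_F(v)\). Choose \(\xi_0\in B\), and let \(\Phi_\Omega(F)\) be the image of the measure \(i_F\,\ell\) under the equivariant map \((g,t)\mapsto g\xi_0\). Conditions (L1)--(L3) hold, and Lemma \ref{lem:extend} extends \(\Phi_\Omega\) to a localization.

Now let \((\pi_k)_*\mu_\Omega\to\mu_W\) weakly, and take for \(\cA\) the bounded continuous functions on \(W\). For \(F\in\cA_+\) let \(\Phi(F)\) be the weak\(^*\) limit of \(\Phi_\Omega(F\circ\pi_k)\) along a fixed non-principal ultrafilter. Conditions (L2) and (L3) are inherited. Since \(B\) is compact, the mass of \(\Phi(F)\) is \(\lim_k\Ent(F\circ\pi_k)=\Ent(F)\). Lemma \ref{lem:extend} applies once more. Finally, a localization restricts to any factor.
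\end{proof}

\begin{remark}\label{rem:ergodic}
If \(A\subseteq W\) is invariant, then \(\Phi(1_A)\) is an invariant measure on \(B\). When \(G\) is not amenable, we may choose \(B\) with no non-zero invariant measure and conclude that \(\Ent(1_A)=0\). Weak Poisson factors of such a group are thus ergodic.
\end{remark}

\subsection{Comparing partitions}

Let \(\Phi\) be a localization for \(W\). For a set \(A\) of measure \(p\in(0,1)\) put
\[ \Phi^\circ(A)=\frac{\Phi(1_A)}{\log(1/p)}, \]
which is a measure of mass \(p\). Set \(\Phi^\circ(A)=0\) when \(p\in\{0,1\}\). For a finite partition \(\cP\) of a subset of \(W\), let \(\Phi^\circ(\cP)=\sum_{A\in\cP}\Phi^\circ(A)\). The next lemma says that two partitions which carry mostly the same information draw it from mostly the same places.

\begin{lemma}\label{lem:compare}
Let \(\cP\) and \(\cP'\) be finite partitions of one set of measure \(q\), and suppose that all their cells have measure at most \(\epsilon\in(0,1)\). Let \(N\ge1\).
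\begin{enumerate}[(a)]
\item If the common refinement \(\cP\vee\cP'\) has at most \(N\) non-empty cells, then
\[ \|\Phi^\circ(\cP)-\Phi^\circ(\cP')\|\le 2\Bigl(\frac{q\log N+1}{\log(1/\epsilon)}-q\Bigr). \]
\item If each cell of either partition meets at most \(N\) cells of the other, then
\[ \|\Phi^\circ(\cP)-\Phi^\circ(\cP')\|\le \frac{4q\log N}{\log(1/\epsilon)}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
We use two facts. If two positive measures of mass \(p\) are dominated by \(\sigma\), then their distance is at most \(2(\|\sigma\|-p)\). And if a set of measure \(p>0\) is cut into at most \(N\) pieces \(A_j\), then \(\sum_j\Ent(1_{A_j})\le p\log(N/p)\) by concavity.

(a) By (L2), both \(\Phi^\circ(\cP)\) and \(\Phi^\circ(\cP')\) are dominated by \(\sum_{A\in\cP\vee\cP'}\Phi(1_A)/\log(1/\epsilon)\). The mass of this measure is at most \((q\log N+1)/\log(1/\epsilon)\).

(b) Let \(A\in\cP\) have measure \(p>0\), and let \(A_j\) be the cells of \(\cP\vee\cP'\) inside it. The measure \(\sum_j\Phi(1_{A_j})/\log(1/p)\) dominates both \(\Phi^\circ(A)\) and \(\sum_j\Phi^\circ(A_j)\), and its mass is at most \(p+p\log N/\log(1/\epsilon)\). Summing over \(A\), we get
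\[ \|\Phi^\circ(\cP)-\Phi^\circ(\cP\vee\cP')\|\le \frac{2q\log N}{\log(1/\epsilon)}. \]
The same holds for \(\cP'\).
\end{proof}

\section{Equivariant measures}
\label{sec:measures}

Let \(C\) be a cross section of a free action, and let \(R\subseteq E_C\) be a Borel subequivalence relation. A map \(\kappa:C\to\Prob(B)\) is \emph{\(R\)-equivariant} if \(\kappa_{z'}=\rho(z,z')\kappa_z\) whenever \(z\,R\,z'\). We first record a form of a standard Hilbert space argument.

\begin{lemma}\label{lem:convex}
Let \(\sigma:C\to\Prob(B)\) be Borel, and let \(c>0\). If \(\|\sigma_{z'}-\rho(z,z')\sigma_z\|\le2(1-c)\) for all \(z\,R\,z'\), then there is an \(R\)-equivariant Borel map \(C\to\Prob(B)\).
\end{lemma}

\begin{proof}
The countable sets \(\Sigma_z=\{\rho(z',z)\sigma_{z'}:z'\,R\,z\}\) satisfy \(\Sigma_{z'}=\rho(z,z')\Sigma_z\), and have diameter at most \(2(1-c)\). Choose \(\beta\in\Prob(B)\) with respect to which all members of \(\Sigma_z\) are absolutely continuous. Any two of their densities satisfy
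\[ \int\sqrt{ff'}\,d\beta\ge\int\min(f,f')\,d\beta\ge c. \]
Hence every vector in the closed convex hull of the square roots of these densities in \(L^2(\beta)\) has norm at least \(\sqrt c\). Let \(\zeta\) be the unique shortest vector of this hull, and put \(\kappa_z=\zeta^2\beta/\|\zeta\|_2^2\).

If \(\beta\ll\beta'\), then multiplication by \(\sqrt{d\beta/d\beta'}\) is an isometry between the corresponding hulls. So \(\kappa_z\) depends only on \(\Sigma_z\), and \(\kappa\) is \(R\)-equivariant. To see that it is Borel, enumerate \(\Sigma_z=\{\sigma_z^i:i\ge1\}\) in a Borel way, take \(\beta=\sum_i2^{-i}\sigma^i_z\), and choose the densities to be jointly Borel. By the parallelogram law, \(\zeta\) is the limit in \(k\) of the first rational convex combination whose norm is within \(1/k\) of the infimum.
\end{proof}

The following proposition is the main technical result. Its first case is used for weak Poisson factors, and its second for products. The section of a set \(Z\subseteq X\times W\) over \(x\in X\) is denoted by \(Z_x\).

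\begin{proposition}\label{prop:key}
Let \(X\) and \(W\) be p.m.p.\ actions such that \(W\) has a localization of entropy and \(Y=X\times W\) is free. Let \(C\) be a cross section of \(Y\), and let \(R\subseteq E_C\) be a Borel subequivalence relation. Assume one of the following:
\begin{enumerate}[(I)]
\item \(X\) is a single point, and \(\dimp\rho(R)<d\);
\item \(\mu_W(C_x)=0\) for all \(x\in X\), and \(\rho(R)\) is countable.
\end{enumerate}
Then, off an invariant null set, there is an \(R\)-equivariant Borel map \(C\to\Prob(B)\).
\end{proposition}

\begin{proof}
Cover \(\rho(R)\) by countably many \(s\)-thin sets \(S_i\), where \(s<d\). In case (II) take the \(S_i\) to be singletons and \(s=0\).

Let \(U\) be as in \eqref{eq:transverse}. Let \(V\subseteq U\) be the image of a half-open cube under a chart defined in a neighborhood of the closed cube, and let \(\cQ_n\) be the dyadic partition of \(V\) into \(2^{dn}\) cells. The cells have diameter \(O(2^{-n})\) and Haar measure \(O(2^{-dn})\), and a set of diameter \(O(2^{-n})\) meets boundedly many of them. Each \(y\in VC\) is uniquely a product \(u(y)z(y)\) with \(u(y)\in V\) and \(z(y)\in C\). For Borel \(Z\subseteq VC\) and \(x\in X\), consider the partition of \(Z_x\) according to the approximate value of \(u\):
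\[ \cP_n(Z,x)=\{(Z\cap QC)_x:Q\in\cQ_n\}. \]

Its cells have measure at most \(\epsilon_n(x)=\max_{Q\in\cQ_n}\mu_W((QC)_x)\), and we claim that \(\epsilon_n(x)\to0\) for every \(x\). In case (I), \eqref{eq:transverse} gives \(\epsilon_n=O(2^{-dn})\). In case (II), the finite measure \(Q\mapsto\mu_W((QC)_x)\) on \(V\) has no atoms, since its mass at \(u\) is \(\mu_W(C_{u^{-1}x})=0\). As \(V\) is relatively compact, sets of small diameter have uniformly small measure.

\medskip
\textbf{Step 1:} Constructing measures on \(B\). Put
\[ \theta_n(Z)=\int_X\Phi^\circ\bigl(\cP_n(Z,x)\bigr)\,d\mu_X(x). \]
The integrand is Borel by the continuity in Lemma \ref{lem:extend}. Its mass is at most \(\mu_W(Z_x)\), with equality once \(\epsilon_n(x)<1\). So \(\|\theta_n(Z)\|\to\mu_Y(Z)\). If \(Z=Z_1\sqcup Z_2\), then Lemma \ref{lem:compare}(b) with \(N=2\) and dominated convergence give
\[ \|\theta_n(Z)-\theta_n(Z_1)-\theta_n(Z_2)\|\to0. \]
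Let \(\theta(Z)\) be the weak\(^*\) limit of \(\theta_n(Z)\) along a fixed non-principal ultrafilter. The set function \(\theta\) is finitely additive and \(\|\theta(Z)\|=\mu_Y(Z)\), so it is countably additive. Since the space of continuous functions on \(B\) is separable, the Radon--Nikodym and Riesz theorems provide a Borel map \(\tau:VC\to\Prob(B)\) such that
\[ \theta(Z)=\int_Z\tau_y\,d\mu_Y(y)\qquad\text{for all Borel }Z\subseteq VC. \]

\medskip
\textbf{Step 2:} Comparing two points of an orbit. We show that for every \(g\in G\),
\begin{equation}\label{eq:overlap}
\|\tau_{gy}-g\tau_y\|\le 2s/d\quad\text{for almost all } y\in VC\cap g^{-1}VC\text{ such that } z(y)\,R\,z(gy).
\end{equation}
For \(y\in VC\cap g^{-1}VC\) let \(\lambda(y)=\rho(z(y),z(gy))\). Freeness gives
\[ u(gy)=g\,u(y)\,\lambda(y)^{-1}. \]
Fix \(i\), and let \(Z\) be any Borel subset of \(\lambda^{-1}(S_i)\). Consider the two partitions of \(Z_x\) given by
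\[ \cP=\cP_n(Z,x),\qquad \cP'=g^{-1}\cP_n(gZ,gx). \]
The first records the cell of \(\cQ_n\) that contains \(u(y)\), and the second records the cell that contains \(u(gy)\). All their cells have measure at most \(\max(\epsilon_n(x),\epsilon_n(gx))\). By (L3) and invariance of the measures, the integrals of \(\Phi^\circ(\cP)\) and \(\Phi^\circ(\cP')\) over \(x\) are \(\theta_n(Z)\) and \(g^{-1}\theta_n(gZ)\).

The group operations are Lipschitz on compact sets and \(S_i\) is \(s\)-thin. So for \(Q\in\cQ_n\), each of the sets \(gQS_i^{-1}\) and \(g^{-1}QS_i\) is covered by \(O(2^{sn})\) sets of diameter \(O(2^{-n})\). Hence each cell of either partition meets at most \(K2^{sn}\) cells of the other, where \(K\) does not depend on \(n\) or \(x\).

In case (I) we apply Lemma \ref{lem:compare}(a) with \(N=K2^{(d+s)n}\) and with \(\epsilon\) a constant multiple of \(2^{-dn}\). In case (II) we apply Lemma \ref{lem:compare}(b) with \(N=K\), followed by dominated convergence. Either way,
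\[ \limsup_n\|\theta_n(Z)-g^{-1}\theta_n(gZ)\|\le\frac{2s}{d}\,\mu_Y(Z). \]
For a continuous function \(f\) on \(B\) with \(|f|\le1\) this yields
\[ \Bigl|\int_Z(\tau_y-g^{-1}\tau_{gy})(f)\,d\mu_Y(y)\Bigr|\le\frac{2s}{d}\,\mu_Y(Z). \]
Since \(Z\) was arbitrary, the integrand is bounded by \(2s/d\) almost everywhere on \(\lambda^{-1}(S_i)\). Letting \(f\) range over a countable dense set and \(i\) over all indices, we obtain \eqref{eq:overlap}.

\medskip
\textbf{Step 3:} Returning to the cross section. For \(z\in C\) put
\[ \sigma_z=\frac1{m(V)}\int_Vu^{-1}\tau_{uz}\,dm(u). \]
By Fubini's theorem and \eqref{eq:transverse}, \(\nu\)-almost every \(z\) has the following property: for almost all \((u,g)\in V\times G\), the point \(y=uz\) is not an exception to \eqref{eq:overlap}. Take such a \(z\), and let \(z'=\gamma z\) be \(R\)-related to it. Right translations preserve \(m\)-null sets, so we may substitute \(g=u'\gamma u^{-1}\), which sends \(uz\) to \(u'z'\). We get
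\[ \|u'^{-1}\tau_{u'z'}-\gamma u^{-1}\tau_{uz}\|\le 2s/d\qquad\text{for almost all }(u,u')\in V\times V. \]
Averaging gives \(\|\sigma_{z'}-\gamma\sigma_z\|\le2s/d\). Discard the orbits of the exceptional points \(z\), and apply Lemma \ref{lem:convex} with \(c=1-s/d\).
\end{proof}

Equivariant measures will be converted into hyperfiniteness by the following familiar argument.

\begin{lemma}\label{lem:reiter}
Let \(C\) be a cross section of a free p.m.p.\ action \(G\acts Y\), let \(R\subseteq E_C\) be a Borel subequivalence relation, and let \(P\le G\) be a closed amenable cocompact subgroup. If there is an \(R\)-equivariant Borel map \(\kappa:C\to\Prob(G/P)\), then \(R\) is hyperfinite off an invariant null set.
\end{lemma}

\begin{proof}
Let \((a_k)\) be a Reiter sequence for \(P\), and let \(b:G/P\to G\) be a Borel section. Since \(b(g\xi)^{-1}gb(\xi)\in P\), we have \(\|gb(\xi)a_k-b(g\xi)a_k\|\to0\) for all \(g\) and \(\xi\). By dominated convergence, the probability measures \(f_k^z=\int b(\xi)a_k\,d\kappa_z(\xi)\) on \(G\) satisfy
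\[ \|f_k^{z'}-\rho(z,z')f_k^z\|\to0\qquad\text{whenever } z\,R\,z'. \]
Choose Borel maps \(c_j:Y\to C\) that enumerate \(C\cap Gy\) for each \(y\). For \(y\in Gz\), let \(c(z,y)\) be the first of the points \(c_j(y)\) that is \(R\)-related to \(z\). It depends on \(z\) only through its \(R\)-class. Let \(p_k^z\) be the image of \(f_k^z\) under \(g\mapsto c(z,g^{-1}z)\). These are Borel families of probability measures on the \(R\)-classes, and \(\|p_k^z-p_k^{z'}\|\to0\) whenever \(z\,R\,z'\). By the theorem of Connes, Feldman, and Weiss \cite{CFW}, in the form given in \cite[Theorem 10.1]{KM}, a countable Borel equivalence relation with such a sequence is hyperfinite almost everywhere.
\end{proof}

\section{Moving points}
\label{sec:moving}

Both constructions in this section work on every orbit. The first one is known in ergodic theory \cite{GS} and, for abelian groups, in the Borel setting \cite{Slutsky-time,BS}. Its proof moves rigid blocks of points by summable amounts, as in \cite{Rudolph76,Slutsky-regular}.

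\begin{proposition}\label{prop:shift}
Let \(C\) be a cross section of a free Borel action, let \(R\subseteq E_C\) be hyperfinite, and let \(\Lambda\le G\) be a countable dense subgroup. There are shifts \(h\), uniformly as close to \(e\) as desired, such that \(\rho^h(R)\subseteq\Lambda\).
\end{proposition}

\begin{proof}
Write \(R\) as an increasing union of finite Borel equivalence relations \(R_n\), where \(R_0\) is equality, and fix a small \(\epsilon>0\). Let \(h_0\equiv e\). Suppose that \(h_n\) has been defined, and that \(\rho_n=\rho^{h_n}\) maps \(R_n\) into \(\Lambda\). In each \(R_{n+1}\)-class choose a point \(z_0\), and in each \(R_n\)-class \(D\) inside it choose a point \(z_D\), all in a Borel way. For \(\lambda_D\in\Lambda\) and \(z\in D\) put
\[ h_{n+1}(z)=\rho_n(z_D,z)\,\lambda_D\,h_n(z_0)\,\rho(z,z_0). \]
The points \(h_{n+1}(z)z\) of the whole \(R_{n+1}\)-class then lie in \(\Lambda h_n(z_0)z_0\), and relative positions within each \(D\) are unchanged. The right-hand side would equal \(h_n(z)\) if \(\lambda_D\) were replaced by \(\rho_n(z_0,z_D)\). Since \(D\) is finite and \(\Lambda\) is dense, we can take for \(\lambda_D\) the first element of \(\Lambda\) such that \(\dist(h_{n+1}(z),h_n(z))<2^{-n-1}\epsilon\) for all \(z\in D\).

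The maps \(h_n\) converge to a Borel map \(h\) within \(\epsilon\) of \(e\), which is a shift when \(\epsilon\) is small. On \(R_n\) we have \(\rho^h=\rho_n\).
\end{proof}

The second construction explains the choice of dimension in the Main Theorem.

\begin{proposition}\label{prop:hausdorff}
Every free Borel action of \(G\) has a cross section whose set of return times has Hausdorff dimension zero.
\end{proposition}

\begin{proof}
Take any cross section \(C\). By the Feldman--Moore theorem, the ordered pairs of distinct \(E_C\)-related points are covered by Borel sets \(M_n\subseteq E_C\), each consisting of pairwise disjoint pairs and having relatively compact image under \(\rho\). List every such set infinitely often.

We define maps \(h_n\) with values in a small compact neighborhood of \(e\), starting with \(h_0\equiv e\). At stage \(n\) choose a fine finite net \(N_n\) in \(\rho^{h_n}(M_n)\). For each \((z,z')\in M_n\), change the value of \(h_n\) at \(z'\) so that \(\rho^{h_{n+1}}(z,z')\) becomes the first nearest point of \(N_n\). The change is uniformly as small as we wish if the net is fine enough. Pick \(r_n\in(0,1)\) with \(|N_n|\,r_n^{1/n}\le2^{-n}\). Make all later changes summable, and so small that the limit shift \(h\) has \(\rho^h(M_n)\) inside the \(r_n\)-neighborhood of \(N_n\).

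Every return time of the shifted cross section, other than \(e\), lies in infinitely many of these neighborhoods. Since \(\sum_n|N_n|\,r_n^a<\infty\) for all \(a>0\), the set of such points has Hausdorff dimension zero.
\end{proof}

\section{Rational cross sections}
\label{sec:main}

We can now assemble the proofs of the results announced in the introduction.

\subsection{The characterization of amenability}

\begin{lemma}\label{lem:amenable}
If the hypotheses of Proposition \ref{prop:key} hold with \(W\) a weak Poisson factor and \(R=E_C\), then \(G\) is amenable.
\end{lemma}

\begin{proof}
Let \(B\) be any non-empty compact metrizable \(G\)-space. Propositions \ref{prop:local} and \ref{prop:key} give an \(E_C\)-equivariant Borel map \(\kappa:C\to\Prob(B)\). The formula \(\kappa_{gz}=g\kappa_z\) extends it to a \(G\)-equivariant Borel map on \(Y\), and \(\int\kappa_y\,d\mu_Y(y)\) is an invariant probability measure on \(B\).
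\end{proof}

\begin{theorem}[Main Theorem]\label{thm:main}
Let \(\Lambda\le G\) be a countable dense subgroup. The following are equivalent.
\begin{enumerate}[(i)]
\item \(G\) is amenable.
\item Every free p.m.p.\ action of \(G\) has a \(\Lambda\)-rational cross section.
\item The Poisson action of \(G\) has a rational cross section.
\item Some weak Poisson factor has a cross section \(C\) with \(\dimp\Ret(C)<d\).
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that \(G\) is amenable, and let \(C\) be a cross section of a free p.m.p.\ action. Lemma \ref{lem:reiter} with \(P=G\) shows that \(E_C\) is hyperfinite off an invariant null set, and Proposition \ref{prop:shift} gives (ii). The implications (ii)\(\Rightarrow\)(iii)\(\Rightarrow\)(iv) are immediate.

Let \(C\) be a cross section of a weak Poisson factor \(W_0\) as in (iv). Then \(C\times\Omega\) is a cross section of the free weak Poisson factor \(W=W_0\times\Omega\), and it has no new return times. Case (I) of Proposition \ref{prop:key} holds for it, so \(G\) is amenable by Lemma \ref{lem:amenable}.
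\end{proof}

\subsection{Subrelations}

\begin{theorem}\label{thm:sub}
Suppose that \(G\) has finitely many connected components, and let \(\Lambda\le G\) be a countable dense subgroup. Let \(C\) be a cross section of a free weak Poisson factor, and let \(R\subseteq E_C\) be a Borel subequivalence relation. The following statements, each understood off an invariant null set, are equivalent.
\begin{enumerate}[(i)]
\item \(R\) is hyperfinite.
\item \(\rho^h(R)\subseteq\Lambda\) for some shift \(h\).
\item \(\dimp\rho^h(R)<d\) for some shift \(h\).
\end{enumerate}
\end{theorem}

\begin{proof}
In view of Proposition \ref{prop:shift}, only (iii)\(\Rightarrow\)(i) needs an argument. Replacing \(C\) and \(R\) by their shifted copies, we may assume that \(h\equiv e\). The group \(G\) has a closed solvable cocompact subgroup \(P\). To find one, divide the identity component by its radical, take an Iwasawa decomposition \(KAN\) of the adjoint group of the quotient, and let \(P\) be the preimage of \(AN\). Now apply Propositions \ref{prop:local} and \ref{prop:key} with \(B=G/P\), and then Lemma \ref{lem:reiter}.
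\end{proof}

\subsection{Extra randomness}

With a cross section \(C\) of an action \(G\acts Y\) one associates the point process \(\Pi(y)=\{g\in G:g^{-1}y\in C\}\), which satisfies \(\Pi(gy)=g\Pi(y)\). If \(C\) is \(\Lambda\)-rational, then \(\Pi(y)\Lambda\) is a single left coset of \(\Lambda\). The next theorem says that an independent Poisson process has no influence on this coset.

\begin{theorem}\label{thm:descent}
Let \(G\) be non-amenable, let \(\Lambda\le G\) be a countable subgroup, and let \(X\) be an ergodic p.m.p.\ action. If \(C\) is a \(\Lambda\)-rational cross section of \(X\times\Omega\), then for almost every \(x\) the coset \(\Pi(x,\omega)\Lambda\) is almost surely constant in \(\omega\). Moreover, \(X\) itself has a \(\Lambda\)-rational cross section.
\end{theorem}

\begin{proof}
Let \(p(x)=\mu_\Omega(C_x)\) and \(D=\{x:p(x)>0\}\). Given \(x\), the probability that \(g\in\Pi(x,\omega)\) is \(p(g^{-1}x)\). The number of points of \(\Pi\) in a compact set \(K\subseteq G\) is uniformly bounded, and so
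\begin{equation}\label{eq:atoms}
\sum_{g\in K}p(g^{-1}x)<\infty .
\end{equation}
In particular the map \(G\times D\to X\) is countable-to-one, and \(GD\) is Borel. If \(GD\) were null, then after discarding it we would be in case (II) of Proposition \ref{prop:key}, contrary to Lemma \ref{lem:amenable}. By ergodicity \(GD\) is conull.

Consider the invariant Borel set
\[ T=\{(x,\omega,\omega'):\Pi(x,\omega)\Lambda=\Pi(x,\omega')\Lambda\neq\varnothing\}. \]
For every \(g\), its section \(T_x\) has measure at least \(p(g^{-1}x)^2\). Thus \(T\) has positive measure. The action on \(X\times\Omega\times\Omega\) is ergodic, being a product of an ergodic action and a mixing one, so \(T\) is conull. This proves the first assertion.

Discard the invariant null set of those \(x\) for which \(T_x\) is not conull. Suppose that \(x\) and \(g^{-1}x\) both lie in \(D\). The set of pairs \((\omega,\omega')\) with \(e\in\Pi(x,\omega)\) and \(g\in\Pi(x,\omega')\) has positive measure, so it meets \(T_x\), whence \(g\in\Lambda\). We have shown that \(\Ret(D)\subseteq\Lambda\).

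It remains to find a cross section inside \(D\). Let \((O_l)\) be a countable neighborhood base at \(e\), and put
\[ D_{k,l}=\{x: p(x)>1/k,\ \text{and } p(gx)\le1/k\text{ for all } g\in(\Lambda\cap O_l)\setminus\{e\}\}. \]
These sets are Borel, and \(\Ret(D_{k,l})\cap O_l\subseteq\{e\}\). By \eqref{eq:atoms} they cover \(D\). So one of the sets \(GD_{k,l}\) has positive, and hence full, measure.
\end{proof}

\section{Point sets and tilings}
\label{sec:tilings}

We close with two geometric applications. A random point set or tiling is said to be a weak Poisson factor if it is given by an equivariant Borel function on a weak Poisson factor \(Y\). Multiplying by \(\Omega\), we may always assume that \(Y\) is free.

\subsection{Distances}

Let \(M=G/K\) be a Riemannian symmetric space of non-compact type, where \(G\) is the identity component of the isometry group and \(K\) is the stabilizer of a point \(o\). The group \(G\) is not amenable. Lattice orbits, cut-and-project sets, and processes of finite local complexity have only countably many distances, so the following theorem excludes all of them.

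\begin{theorem}\label{thm:distances}
Let \(\Sigma\) be an invariant random non-empty locally finite subset of \(M\) that is a weak Poisson factor. If a set \(\Delta\subseteq[0,\infty)\) almost surely contains all distances between points of \(\Sigma\), then \(\dimp\Delta=1\).
\end{theorem}

\begin{proof}
Suppose that \(\dimp\Delta<1\). Enlarging \(\Delta\), we may assume that it is Borel. Take a cross section \(C_0\) of \(Y\) and a Borel map \(h:C_0\to G\) such that \(o\in\Sigma(h(z)z)\) for all \(z\). Let \(O\) be a small neighborhood of \(e\), and choose \(g_0\) so that \(A=h^{-1}(g_0O)\) is not null. The set \(C=\{h(z)z:z\in A\}\) is a translate of a small shift of \(A\), so \(e\) is isolated in \(\Ret(C)\). By Remark \ref{rem:ergodic}, \(GC\) is conull. Thus \(C\) is a cross section.

If \(z\) and \(gz\) lie in \(C\), then \(o\) and \(g^{-1}o\) lie in \(\Sigma(z)\). Hence \(\Ret(C)\subseteq K\cup f^{-1}(\Delta\setminus\{0\})\), where \(f(g)\) is the distance in \(M\) from \(o\) to \(go\). The function \(f\) is a submersion on \(G\setminus K\), so in suitable local coordinates the second set is contained in \(\Delta\times\mathbb{R}^{d-1}\). Therefore \(\dimp\Ret(C)\le d-1+\dimp\Delta<d\), contradicting Theorem \ref{thm:main}.
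\end{proof}

\subsection{Polygons in the hyperbolic plane}

Tiles that do not meet edge to edge may slide past each other, and the distances between their vertices may then fill an interval. To handle this we apply Theorem \ref{thm:sub} to the parts of the tiling that cannot slide.

\begin{theorem}\label{thm:tilings}
Let \(G=\mathrm{PSL}_2(\mathbb{R})\). No invariant random tiling of the hyperbolic plane by isometric copies of finitely many compact geodesic polygons is a weak Poisson factor.
\end{theorem}

\begin{proof}
Suppose that \(y\mapsto\mathcal{T}(y)\) is such a tiling. Cutting each tile along the geodesics that extend its own sides, we may assume that the tiles are convex. Let \(T_1,\dots,T_k\) represent the \(G\)-congruence classes of tiles, each placed so as to contain the base point \(o\) in its interior. Their stabilizers are finite, so
\[ C=\{y\in Y: T_i\in\mathcal{T}(y)\text{ for some } i\} \]
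is a cross section. A point \(g^{-1}y\in C\) corresponds to the tile \(gT_i\) of \(\mathcal{T}(y)\). Each tile corresponds to at least one and at most boundedly many points of \(C\). By comparison of areas, each tile touches boundedly many others.

\medskip
\textbf{Step 1:} Rigid clusters. Suppose that two tiles share a segment of positive length. Let \(I\) be the maximal geodesic interval, possibly unbounded, that contains this segment and lies in the union of the boundaries of the tiles. An interior point of \(I\) that is not a vertex of any tile lies on exactly two edges. Both are contained in \(I\), and their tiles are on opposite sides of \(I\). So the tiles on each side subdivide \(I\) into edges.

Call \(I\) a \emph{fault} if the two subdivisions have no common vertex. An endpoint of \(I\) would be a common vertex, so faults are complete geodesics. A point where two faults cross would be one as well, so distinct faults are disjoint. Say that the two tiles are \emph{locked} if \(I\) is not a fault, and call the classes of the equivalence relation generated by locking \emph{clusters}. Locking is witnessed by finitely many tiles, so belonging to one cluster defines a Borel equivalence relation \(R\subseteq E_C\).

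Measuring along \(I\) from a common vertex, we see that the offset between the edges of two locked tiles is an integer combination of the side lengths of \(T_1,\dots,T_k\). Locked tiles thus have only countably many possible relative positions, and \(\rho(R)\) is countable. By Theorem \ref{thm:sub}, \(R\) is hyperfinite off an invariant null set.

\medskip
\textbf{Step 2:} An isoperimetric inequality. Let \(\mathcal{F}\) be a non-empty finite subset of a cluster, and let \(\partial\mathcal{F}\) consist of the other tiles of that cluster which touch a tile of \(\mathcal{F}\). We claim that \(|\mathcal{F}|=O(|\partial\mathcal{F}|)\), with a constant that depends only on \(T_1,\dots,T_k\).

Let \(F\) be the union of the tiles in \(\mathcal{F}\). A \emph{corner} is a boundary point of \(F\) near which \(F\) is not a half-plane; it is a vertex of some tile. Every corner \(v\) lies on a tile of \(\partial\mathcal{F}\). Indeed, if \(v\) is not on a fault, then all tiles around \(v\) belong to one cluster, and some but not all of them are in \(\mathcal{F}\). If \(v\) is on a fault, then the tiles around \(v\) on a given side of it belong to one cluster. Were there no tile of \(\partial\mathcal{F}\) at \(v\), then on each side either all or none of these tiles would be in \(\mathcal{F}\), and \(v\) would not be a corner.

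It follows that \(F\) has \(O(|\partial\mathcal{F}|)\) corners, and that its oriented boundary is a sum of \(O(|\partial\mathcal{F}|)\) geodesic segments. The area of \(F\) is the sum of the signed areas of the triangles spanned by \(o\) and these segments. A hyperbolic triangle has area less than \(\pi\), however long its sides are. Since the areas of the tiles are bounded below, the claim follows.

\medskip
\textbf{Step 3:} The contradiction. Join two distinct \(R\)-related points of \(C\) by an edge if their tiles touch or coincide. This Borel graph has bounded degree. By Step 2 there is \(c>0\) such that, in every finite subset of an \(R\)-class, at least a fraction \(c\) of the points have a neighbor outside of the subset.

Write \(R\) as an increasing union of finite Borel equivalence relations \(R_n\), and let \(A_n\) be the set of points that have a neighbor outside of their \(R_n\)-class. The group \(G\) is unimodular, so \(\nu\) is invariant, and therefore \(\nu(A_n)\ge c\,\nu(C)>0\) for all \(n\). But the sets \(A_n\) decrease to the empty set.
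\end{proof}

\end{document}
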